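\documentclass[11pt]{amsart}
\usepackage{amssymb}
\parskip=\smallskipamount
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\e}{\epsilon}
\newcommand{\di}{\partial}
\newcommand{\zz}{{\zeta\bar\zeta}}
\newcommand{\jet}{\operatorname{jet}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title[The Oka principle for Calabi--Yau manifolds]
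{The parametric Oka principle for maps from bordered Riemann surfaces
to Calabi--Yau manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $D$ be a bordered Riemann surface, and let $Y$ be a compact K\"ahler
manifold with vanishing, or more generally semipositive, first Chern class.
We prove that the Banach manifold of holomorphic maps $\bar D\to Y$ is
homotopy equivalent to the space of all continuous maps, and that evaluation
of jets at finitely many points is a Serre fibration. The proof uses Morse
theory on the mapping space instead of sprays.
\end{abstract}
\maketitle

\section{Introduction}
Let $D$ be a relatively compact, smoothly bounded domain in an open Riemann
surface $R$, and let $Y$ be a complex manifold. Denote by $L(D,Y)$ one of the
spaces $\cA^{k,\alpha}(D,Y)$, $\cA^\infty(D,Y)$, $L^{k,p}_\cO(D,Y)$ $(kp>2)$
of maps $\bar D\to Y$ which are holomorphic in $D$ and belong to the indicated
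H\"older or Sobolev class. Forstneri\v c \cite{F} showed that these are complex
Banach or Fr\'echet manifolds. What do they look like globally, and how does
the answer depend on the geometry of $Y$? We determine their homotopy type
for all compact Calabi--Yau manifolds.

Given a finite set $\Lambda\subset D$ and an integer $l\ge0$, let $\cJ$ be the
product over $a\in\Lambda$ of the manifolds of $l$-jets at $a$ of holomorphic
maps to $Y$, and let $\jet\colon L(D,Y)\to\cJ$ be the evaluation map.
The following result is proved in \S2.

\begin{theorem}\label{main}
Let $Y$ be a compact connected K\"ahler manifold such that $c_1(Y)$ is
represented by a smooth semipositive $(1,1)$-form; for instance, let $c_1(Y)=0$.
\begin{itemize}
\item[(i)] The inclusion $L(D,Y)\hookrightarrow\cC(\bar D,Y)$ is a homotopy
equivalence.
\item[(ii)] The map $\jet\colon L(D,Y)\to\cJ$ is a surjective Serre fibration.
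\item[(iii)] The inclusion of any fiber of this map into the space of continuous
maps $\bar D\to Y$ with the same values on $\Lambda$ is a weak homotopy
equivalence.
\end{itemize}
\end{theorem}

The theorem applies to every smooth quintic threefold and to every compact
hyperk\"ahler manifold. No projectivity or genericity is assumed, and the
conformal structure of $D$ is arbitrary. Here are two special cases.

\begin{corollary}\label{cor}
For $Y$ as in Theorem \ref{main}, the manifold of holomorphic annuli of any given
modulus in $Y$ is homotopy equivalent to the free loop space of $Y$. The space of
holomorphic discs $\bar\D\to Y$ with any given finite jet at $0$ is nonempty and
weakly contractible.
\end{corollary}

Let us recall what was known. Statements of this kind belong to Oka theory, and
they have been proved for Oka manifolds $Y$; see \cite[Ch.~5]{Fbook}, and
\cite{DF,F26} for maps with boundary regularity. The class of Oka manifolds has
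recently been shown to contain all K3 surfaces \cite{OAI2}, all Calabi--Yau
hypersurfaces of multidegree $(2,\ldots,2)$ in $(\mathbb P^1)^{m}$ \cite{XZ}, and
all rationally connected projective manifolds \cite{ADGWX}. These results rest on
special geometric structure which provides holomorphic families of entire curves.
We know of no such families on an arbitrary Calabi--Yau manifold. The Oka-1
property of Alarc\'on and Forstneri\v c \cite{AF,FL} concerns individual maps from
Riemann surfaces, and its definition involves no parameters.

The closest earlier work, as far as the method is concerned, is OpenAI's proof
\cite{OAI1} of Kobayashi's conjecture that compact hyperbolic K\"ahler manifolds
have ample canonical bundle; see also Iwai \cite{Iwai} and Li, Sun, Wang and Zhou
\cite{LSWZ}. There one takes an extremal disc $f$ for an area functional and sums
the second variations along a holomorphic frame of $f^*TY$ which is unitary on the
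boundary, so that only the Ricci curvature remains. We borrow this idea.
Theorem \ref{main} (ii) implies that the Kobayashi pseudometric of $Y$ vanishes.
That consequence involves no parameters and is close in spirit to the cited
papers, and we claim no priority for it. The contribution of this paper is the
parametric theorem, which cannot be reached by minimization.

Theorem \ref{main} is deduced from the following result on enlarging the domain of
a family of maps. Write $\D_t=\{\zeta\in\C\colon|\zeta|<t\}$ and $\D=\D_1$.
Let $\pi\colon X\to\D$ be a proper holomorphic map from a Riemann surface, let
$\Lambda\subset X$ be finite, and assume that $\pi(\Lambda)$ and all critical values
of $\pi$ lie in $\D_{r_0}$, $r_0<1$. Set $X_t=\pi^{-1}(\D_t)$ and
\[
 \cM=\{(t,f)\colon r_0<t<1,\ f\in L^{1,3}_\cO(X_t,Y)\}.
\]
The natural topology of $\cM$ is described in \S3.

\begin{theorem}\label{expansion}
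Let $Y$ be as in Theorem \ref{main}, let $P$ be a compact polyhedron, and let
$r_0<r_1<r_2<r_3<1$. Every continuous map $P\to\cM\cap\{t\ge r_1\}$ is homotopic in
$\cM$ to a map into $\{t\ge r_2\}$. The homotopy can be chosen to preserve the
$l$-jets on $\Lambda$, and to be stationary at the points of $P$ where $t\ge r_3$.
\end{theorem}

We give an outline of the proof, which occupies \S3 and \S4. We push the family
downwards for the function $\log E-\lambda\log t$, where $E$ is an energy and
$\lambda$ is a large constant. A family of dimension $d$ can only be stopped at
critical points of Morse index at most $d$, and Lemma \ref{critical} shows that there
are none. The main difficulty is the lack of compactness. A bubble can be discarded
from a minimizing sequence, but not from a continuous family. We therefore add to
the area a repulsive self-interaction of the area measure, with a kernel of type
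$\log\log(1/|\zeta-\zeta'|)$. This term prevents bubbling, its Levi form is negative
up to boundary terms, and its first variation is controlled by its Levi form.

The last property is modeled on the estimate of Donnelly and Fefferman \cite{DoF}.
The use of holomorphic sections to bound a Morse index from below recalls Micallef
and Moore \cite{MM}. The deformation argument in \S4 adapts familiar ideas from
min-max theory, namely index bounds \cite{LS} and Struwe's monotonicity trick
\cite{St}. For Stein manifolds and Mergelyan's theorem on Riemann surfaces we refer
to \cite{Fbook} and \cite{FFW}.

\section{The homotopy type of manifolds of holomorphic maps}
In this section we derive Theorem \ref{main} from Theorem \ref{expansion}.
We use \cite[Theorem 1.2]{F} in the following form; note that holomorphic vector
bundles on open Riemann surfaces are trivial. {\em If $f\colon\bar D\to Y$ is
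continuous, and holomorphic in $D$, then the graph of $f$ has a neighborhood in
$R\times Y$ which admits a fiber preserving biholomorphic map onto an open subset of
$R\times\C^n$, $n=\dim Y$, with convex fibers.} We call such a neighborhood a
{\em tube}. In a tube the map $\jet$ is linear, and it has a linear right inverse
with values in $\cO(R)^n$. Hence a small error in the jets can be removed by a small
correction which depends continuously on the error.

Choose a connected, finite, piecewise smooth graph $\Gamma\subset D$ containing
$\Lambda$ such that $\bar D$ is a regular neighborhood of $\Gamma$. We need a
version of Hilbert's lemniscate theorem.

\begin{lemma}\label{lemniscate}
Given neighborhoods $U\supset\Gamma$ and $U'\supset\bar D$, there are a domain
$X\subset U'$, a proper holomorphic map $\pi\colon X\to\D$ and numbers
$0<r_0<r_1<r_2<1$ such that $\Gamma$ and all critical points of $\pi$ lie in
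$X_{r_0}$, $\bar X_{r_1}\subset U$, and $\bar D\subset X_{r_2}$.
\end{lemma}

\begin{proof}
Choose smoothly bounded regular neighborhoods $D_0,D_1$ of $\Gamma$ with
$D_0\Subset U\cap D$ and $D\Subset D_1\Subset U'$. Let $\rho$ equal $0$ on $\bar D_0$
and $1$ on $bD_1$, and be harmonic in between. Since $D_1\setminus\bar D_0$ is a union
of annuli, $\rho$ has no critical points there. Fix a small $c>0$ with
$\{\rho\le4c\}\subset U$ and $\bar D\subset\{\rho<1-4c\}$.

The function $1-\rho$ is the Green potential in $D_1$ of a measure on $bD_0$.
Approximating this measure by point masses of weight $1/k$, we obtain for
arbitrarily large $k$ a function $\rho'$ which is $\cC^1$ close to $\rho$ on
$W=\{c\le\rho\le1-c\}$, and such that $k\rho'$ is locally the logarithm of the modulus
of a holomorphic function. Holomorphic $1$-forms on $R$ have arbitrary periods. We
can therefore make the conjugate periods of $k\rho'$ lie in $2\pi\Z$ by adding a
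harmonic function from a bounded family independent of $k$. This gives
$F\in\cO(D_1)$ such that $k^{-1}\log|F|$ is $\cC^1$ close to $\rho$ on $W$. Take
$\pi=e^{-k(1-2c)}F$ and $X=\{\rho<1-c,\ |\pi|<1\}$, and let $r_0,r_1,r_2$ correspond to
the values $2c,3c,1-3c$ of $k^{-1}\log|F|$. The maximum principle gives
$\{\rho\le c\}\subset X_{r_0}$, and the lemma follows.
\end{proof}

\begin{proposition}\label{parametric}
Let $Y$ be as in Theorem \ref{main}, and let $Q\subset P$ be compact polyhedra.
Let $\sigma\colon P\to\cJ$ and $f\colon P\to\cC(\bar D,Y)$ be continuous maps such
that $f_p$ and $\sigma(p)$ have the same values on $\Lambda$. Assume that $f|_Q$ is a
continuous lifting of $\sigma|_Q$ to $L(D,Y)$. Then $f$ is homotopic, relative to $Q$
and with fixed values on $\Lambda$, to a continuous lifting $P\to L(D,Y)$ of $\sigma$.
\end{proposition}

\begin{proof}
{\em Step 1: Reduction near $Q$.} The lifting over $Q$ extends to a neighborhood of
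$Q$. Indeed, triangulate $P$ finely and extend over one simplex at a time, working in
a tube and correcting the jets. Near $Q$ the extension is uniformly close to $f$,
and we join the two by short geodesics. Thus we may assume that $f$ is a lifting of
$\sigma$ over a compact neighborhood $Q_2$ of $Q$.

Choose finitely many continuous functions $\theta_i\colon Q_2\to[0,1]$ such that the
sets $\{\theta_i=1\}$ cover $Q_2$, and the graphs of the maps $f_p$ with
$p\in\operatorname{supp}\theta_i$ lie in one tube. For $i=1,2,\ldots$ in turn, let
$g_p$ represent $f_p$ in the $i$-th tube. Mergelyan's theorem, a partition of unity in
$p$ and a correction of jets give a uniformly close family $\tilde g_p$ with the same
jets, holomorphic on a fixed neighborhood of $\bar D$. Replace $g_p$ by
$(1-\theta_i)g_p+\theta_i\tilde g_p$. Maps which already extend holomorphically across
$bD$ keep this property. In this way we deform $f|_{Q_2}$, through liftings of
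$\sigma$, to a family which is holomorphic on a fixed neighborhood $U'$ of $\bar D$.

Let $Q_1$ be a polyhedral neighborhood of $Q$ in the interior of $Q_2$. Apply the
deformation with a cut-off function in $p$ which equals $1$ near the frontier of $Q_1$
and vanishes near $Q$ and off $Q_2$. Then remove the interior of $Q_1$ from $P$, and
replace $Q$ by the frontier of $Q_1$. We may now assume that for $p$ in a neighborhood
of $Q$ the maps $f_p$ form a continuous family of holomorphic maps $U'\to Y$ with jets
$\sigma(p)$.

{\em Step 2: Approximation on $\Gamma$.} A continuous function on $\Gamma$ is a uniform
limit of functions holomorphic near $\Gamma$ whose jets on $\Lambda$ are arbitrarily
prescribed, subject to having the given values. To see this, replace the function by
the prescribed Taylor polynomials on tiny discs around the points of $\Lambda$, apply
Mergelyan's theorem, and correct the jets. A partition of unity gives the same
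statement for families over $P$. A family which is holomorphic with the prescribed
jets for $p$ near $Q$ can be left unchanged for $p$ in a smaller neighborhood of $Q$.
By embedding and holomorphic retraction, all this holds for maps into any Stein
manifold.

Let $\bar Y$ be the conjugate manifold of $Y$. The diagonal in $Y\times\bar Y$ is totally
real, so it has a Stein neighborhood $Z$ by Grauert \cite{Gr}. Approximating
$(f_p,f_p)\colon\Gamma\to Z$ we find maps $G_p$ into $\bar Y$, holomorphic near $\Gamma$
and close to $f_p$ on $\Gamma$. Now approximate $(f_p,G_p)\colon\Gamma\to Z$ with the
jets $(\sigma(p),\jet G_p)$, and project to $Y$. We obtain a continuous family
$\tilde f_p$ of holomorphic maps on a neighborhood $U$ of $\Gamma$, with jets
$\sigma(p)$, close to $f_p$ on $\Gamma$ and equal to $f_p$ for $p$ near $Q$.

{\em Step 3: Enlarging the domain.} Apply Lemma \ref{lemniscate} and pick
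$r_3\in(r_2,1)$. Choose a continuous function $t\colon P\to[r_1,r_3]$ which equals $r_3$
on $Q$, and equals $r_1$ outside a small neighborhood of $Q$. Then
$p\mapsto(t(p),\tilde f_p)$ is a continuous map to $\cM$. Theorem \ref{expansion} deforms
it to a family of maps which are holomorphic on $X_{r_2}\supset\bar D$. This is a lifting
of $\sigma$ to $L(D,Y)$ which agrees with $f$ over $Q$. On $\Gamma$ it is homotopic to
$f$ relative to $Q$ and $\Lambda$. As $\Gamma$ is a deformation retract of $\bar D$, the
same is true on $\bar D$.
\end{proof}

{\em Proof of Theorem \ref{main}.}
Taking for $(P,Q)$ a ball and its boundary, and for $\sigma$ a constant map, we obtain
(iii). With $\Lambda=\emptyset$ this gives a weak homotopy equivalence in (i). It is a
homotopy equivalence since both spaces are absolute neighborhood retracts \cite{Pa}.
The evaluation $\cC(\bar D,Y)\to Y^\Lambda$ is a surjective fibration, so (ii) follows by
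taking for $(P,Q)$ the pairs $(\text{point},\emptyset)$ and
$([0,1]^{d+1},[0,1]^d\times\{0\})$. \qed

\section{An energy function and its critical points}
We keep the notation of Theorem \ref{expansion}. By Yau's theorem \cite{Yau}, $Y$ has a
K\"ahler form $\omega$ with nonnegative Ricci curvature. Let $q$ be the degree of $\pi$,
and set $N=nq$. Fix $r_*\in(r_0,r_1)$; from now on we only consider points of $\cM$ with
$t>r_*$. Choose a polynomial $h_0$ with all zeros in $\D_{r_0}$ such that $h_0\circ\pi$
vanishes to order $>l$ on $\Lambda$. We identify a function of $\zeta\in\D$ with its
pull-back to $X$.

Let $\varrho_t\colon\bar X_{r_1}\to\bar X_t$ be a smooth family of diffeomorphisms which
cover radial maps, equal the identity near $\bar X_{r_0}$, and cover
$\zeta\mapsto t\zeta/r_1$ near the boundary. We give $\cM$ the metrizable topology in which
$t$ converges and $f\circ\varrho_t$ converges in the Sobolev class $L^{1,3}$. The
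restriction $(t,f)\mapsto(t-s,f|_{X_{t-s}})$ is jointly continuous in $(t,f)$ and $s\ge0$.

Charts on $\cM$ are obtained as follows. The sheaf $\pi_*\cO_X$ is free; let
$\beta_1,\ldots,\beta_q$ be a basis. A tube identifies $f$ with a map
$\sum g_i(\zeta)\beta_i\colon X_t\to\C^n$, and hence with $g=(g_i)\colon\D_t\to\C^N$. Write
\begin{equation}\label{chart}
 g(\zeta)=j(\zeta)+h_0(\zeta)\,u(\zeta/t),\qquad u\in L^{1,3}_\cO(\D,\C^N),
\end{equation}
where $j$ is a polynomial map of degree $<\deg h_0$. Then $(t,j,u)$ is a chart. Changing
$t$ and $u$ does not affect the jets on $\Lambda$. In a chart, $f\circ\varrho_t$ depends
smoothly on $(t,j,u)$ as an $L^{1,3}$ map, because near the boundary $u$ is evaluated at
points independent of $t$. We shall not need any smoothness of the transition maps.

The derivatives of $f$ in the $u$-directions are the holomorphic sections of $f^*TY$ of
class $L^{1,3}$ which are divisible by $h_0$. We call these sections {\em admissible}. The
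point $(t,f)$ is {\em regular} if the derivative of $u$ belongs to the Hardy space $H^2$.

For sections $v,w$ of $f^*TY$ we define functions on $\D_t$ by summing over the fibers of
$\pi$:
\[
 \langle v,w\rangle(\zeta)=\sum_{\pi(x)=\zeta}\langle v(x),w(x)\rangle_\omega,\qquad
 m=|f_\zeta|^2,\qquad \alpha_v=\langle v,f_\zeta\rangle .
\]
Here $f_\zeta=df/d\zeta$, and the metric is normalized so that $m$ is the density of
$\pi_*f^*\omega$. Integrals without a specified domain are over $\D_t$ with respect to
Lebesgue measure, and $\oint$ denotes the integral over $b\D_t$ with respect to arc length.
In a double integral a prime indicates evaluation at the second variable $\zeta'$.
Thus $A=\int m$ is the area of $f$.

If $f_s$ depends holomorphically on $s\in\C$ and $v=\di_sf_s$, then
\begin{equation}\label{variation}
 \di_sm=\di_\zeta\alpha_v,\qquad \di_s\di_{\bar s}m=\di_\zeta\di_{\bar\zeta}|v|^2 .
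\end{equation}
This is seen on $X_t$ by using a local potential of $\omega$, and pushing forward gives the
identities on $\D_t$ in the sense of distributions. For admissible $v$, both sides are
integrable. For a real variation through not necessarily holomorphic maps, with velocity
$w$, the derivative of the density of $\pi_*f^*\omega$ is $2\Re\di_\zeta\alpha_w$.
At a regular point Stokes' theorem gives
\begin{equation}\label{stokes}
 \int F\,\di_\zeta\alpha_w=-\int F_\zeta\,\alpha_w+\oint F\,\nu_w,
 \qquad \nu_w=\frac{\bar\zeta}{2t}\,\alpha_w .
\end{equation}

Given $\e,\vartheta\in(0,1)$, set
\[
 \delta=1-|\zeta|^2/t^2,\qquad \phi=1+\delta^{3/4},\qquad
 \kappa(\zeta)=\log\log\frac{20}{|\zeta|^2+\vartheta}\quad(|\zeta|\le2).
\]
Direct computation gives $\phi_\zz\le-\frac3{16}\delta^{-5/4}$ and
\begin{equation}\label{kernel}
 0<\kappa\le\log\frac{20}{|\zeta|^2},\qquad |\kappa_\zeta|\le\frac1{|\zeta|},\qquad
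 \kappa_\zz\le-|\kappa_\zeta|^2,\qquad \int_{\D_2}|\kappa_\zz|\le C,
\end{equation}
with $C$ independent of $\vartheta$. In double integrals $\kappa$ and its derivatives are
evaluated at $\zeta-\zeta'$. We define the energy by
\[
 E(t,f)=1+\int\phi\,m+\e\iint\kappa\,m\,m' .
\]
It is smooth in every chart, as one sees by pulling back with $\varrho_t$. We have
$A\le E$, and restriction from $X_t$ to $X_{t-s}$ decreases $E$ by at least
$\int_{\D_t\setminus\D_{t-s}}m$.

\begin{lemma}\label{compact}
Fix positive numbers $\e,E_*,M$ and a compact interval $T\subset(r_*,1)$. Let $\cK$ be the
closure in $\cM$ of the set of all $(t,f)$ such that $f$ is holomorphic near $\bar X_t$ and
\begin{equation}\label{bounds}
 t\in T,\qquad E(t,f)\le E_*,\qquad \oint m\le M .
\end{equation}
If $\vartheta$ is small enough, then $\cK$ is compact, and every point of $\cK$ is regular
and satisfies \eqref{bounds}.
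\end{lemma}

\begin{proof}
Let $f$ be holomorphic near $\bar X_t$ and satisfy \eqref{bounds}. If $\mu$ is the integral
of $m$ over a disc of radius $\sqrt\vartheta$, then
$\e\mu^2\log\log(4/\vartheta)\le E_*$. Given any $\hbar>0$, we can therefore fix $\vartheta$
such that $\mu\le\hbar$ for all these discs. If $\hbar$ is small, the mean value inequality
for holomorphic curves of small area \cite[Lemma 4.3.1]{MS} bounds $df$ on compact subsets
of $X_t$, uniformly in $f$.

It remains to obtain a bound up to the boundary. Away from the critical values of $\pi$,
$m$ is the squared norm of the derivative of a local holomorphic map to $Y^q$. Hence
$\Delta\log m\ge-2\pi C_1m$, where $C_1$ only depends on the curvature of $Y$. Let $U$ be
the Green potential in $\D_t$ with $\Delta U=-2\pi C_1m$. Let $B$ be the Blaschke product of
$\D_t$ with the same zeros as the discriminant $\det(\beta_i(x_k))^2$, where
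$x_1,\ldots,x_q$ are the points over $\zeta$. These zeros lie over the critical values.
The function $m|B|^2e^{-U}$ is bounded, and its logarithm is subharmonic. It is therefore
at most the Poisson integral of $m|_{b\D_t}$, whose $L^{9/5}(\D_t)$ norm is at most $CM$.

On a disc of radius $\sqrt\vartheta/2$, the function $U$ is at most a constant depending on
$\vartheta$ and $E_*$ plus $C_1\int\log(2/|\zeta-\zeta'|)\,d\mu(\zeta')$, where $d\mu$ is a
measure of mass $\le\hbar$. If $23C_1\hbar\le1$, Jensen's inequality bounds $e^U$ in
$L^{23}$ (compare \cite{BM}). By H\"older's inequality $m|B|^2$ is bounded in $L^{5/3}$.
Thus the maps $f\circ\varrho_t$ are bounded in $L^{1,10/3}$. Every sequence of them has a
subsequence which converges uniformly, and in $\cC^1$ on compact subsets of the interior,
and hence in $L^{1,3}$. This proves that $\cK$ is compact.

Along a convergent sequence the derivatives of the coordinates $u$ are bounded in $H^2$.
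Hence the limit is regular, and $\oint m\le M$ by weak lower semicontinuity.
\end{proof}

The next lemma is the main ingredient in the proof of Theorem \ref{expansion}. It is
essential that $C_0$ does not depend on $E_*$, $M$, $\e$ or $\vartheta$.

\begin{lemma}\label{critical}
For every $d\ge0$ there is a constant $C_0$, depending only on $d,n,\pi,h_0,r_0$ and $r_*$,
with the following property. Let $(t,f)$ be a regular point with $E\le E_*$ and
$\oint m\le M$, and let $\e(E_*+M)\le1$. Assume that, in some chart at this point,
\begin{itemize}
\item[(a)] the derivative of $E$ with respect to $u$ vanishes, and
\item[(b)] the Hessian of $E$ with respect to $u$ is not negative definite on any real
subspace of dimension $d+1$.
\end{itemize}
Then there is a tangent vector with $\dot t=t$ and $\dot j=0$ along which $\dot E\le C_0E$.
\end{lemma}

\begin{proof}
We write $C$ for constants with the same dependence as $C_0$. Set
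\[
 \psi(\zeta)=\int\kappa(\zeta-\zeta')\,m(\zeta'),\qquad \Psi=\phi+2\e\psi .
\]
The function $\Psi$ is positive and superharmonic. Since $\e A\le1$, \eqref{kernel} gives
$\int\Psi+\oint\Psi^2\le C$.

{\em Step 1: Frames.} In the chart, holomorphic sections of $f^*TY$ correspond to
holomorphic maps $\D_t\to\C^N$, and $\langle\cdot,\cdot\rangle$ is given by a continuous
Hermitian matrix function $H$. By regularity, $H|_{b\D_t}$ is a positive definite matrix
function of class $L^{1,2}(b\D_t)$. We use the Wiener--Masani factorization theorem
\cite{WM} in this Banach algebra \cite[Chs.~II and V]{CG}: {\em there is a holomorphic matrix
function $e$, invertible on $\bar\D_t$ and with boundary values in $L^{1,2}(b\D_t)$, such
that $e^*He=I$ on $b\D_t$.} The derivative of $e$ lies in $H^2\subset L^4(\D_t)$, so the
columns $e_1,\ldots,e_N$ define holomorphic sections of class $L^{1,3}$.

The determinant of $e^*He$ is the product of $|\det e|^2$, of
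$|\det(\beta_i(x_k))|^{2n}$, and of the determinants of the metric $\omega$ at the points
$f(x_k)$. Since the Ricci curvature is nonnegative, the logarithm of the last factor is
superharmonic. With $B$ as in the previous proof, $\log\det(e^*He)-n\log|B|$ is therefore
superharmonic, and it vanishes on $b\D_t$. Consequently
\begin{equation}\label{det}
 \det(e^*He)\ge|B|^n,\qquad \sum_i|e_i|^2\ge N|B|^{1/q}\ge N|B|^2 ,
\end{equation}
with equality on $b\D_t$. This is the only use of the curvature hypothesis.

Consider the space of admissible sections $h_0\sum p_ie_i$, where the $p_i$ are polynomials
of degree $\le Nd$. By (b), the Hessian of $E$ is nonnegative on a real subspace $V$ of
codimension $\le d$. The complex subspace $V\cap\sqrt{-1}\,V$ has complex codimension
$\le d$, and the Levi form of $E$ is nonnegative on it. Counting dimensions, we find a
polynomial $h_1$ of degree $\le Nd$, with coefficient vector of norm $1$, such that all the
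sections
\[
 v_i=he_i,\qquad h=h_0h_1,\qquad i=1,\ldots,N,
\]
belong to this subspace. Set $\alpha_i=\alpha_{v_i}$, $\nu_i=\nu_{v_i}$, and
$\xi_i=\alpha_i/m$ (with $\xi_i=0$ where $m=0$). Further, put
\[
 S=\sum_i|v_i|^2,\qquad S_0=S-N|hB|^2 .
\]
By \eqref{det}, $S_0\ge0$ on $\D_t$ and $S_0=0$ on $b\D_t$. Also, $S\le S_0+C$.

{\em Step 2: The second variation.} We claim that the quantities
\[
 I_1=\int S_0\,\delta^{-5/4},\qquad
 I_2=\sum_i\iint|\kappa_\zeta|^2\,|\xi_i-\xi_i'|^2\,m\,m'
\]
satisfy
\begin{equation}\label{I}
 I_1\le C,\qquad \e I_2\le C .
\end{equation}
Summing the Levi form of $E$ over the $v_i$ and using \eqref{variation}, we get
\begin{equation}\label{levi}
 0\le\int\Psi\,S_\zz+2\e\sum_i\iint\kappa\,(\di_\zeta\alpha_i)\,
 \overline{(\di_\zeta\alpha_i)'} .
\end{equation}

We first show that $\int\Psi\,\Delta S_0\le\int S_0\,\Delta\Psi$. The function $S_0$ is the
Green potential of the integrable function $-\Delta S_0$. Hence, by Fubini's theorem,
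$\int F\Delta S_0=\int S_0\Delta F$ for every bounded Green potential $F$ of a positive
measure. Write $\Psi$ as the sum of such a potential and a bounded positive harmonic
function $\Psi_1$. The latter is the increasing limit of the potentials
$\min\{\Psi_1,k\log(t/|\zeta|)\}$, so $\int\Psi_1\Delta S_0\le0$. This proves the inequality,
and it also shows that $I_1<\infty$. As $hB$ has bounded derivative and
$\int|\psi_\zz|\le CA$, it follows that
\begin{equation}\label{first}
 \int\Psi\,S_\zz\le C-\tfrac3{16}I_1+2\e\iint\kappa_\zz\,S\,m' .
\end{equation}

Applying \eqref{stokes} in both variables, we find that the $i$-th double integral in
\eqref{levi} equals
\begin{equation}\label{second}
 -\iint\kappa_\zz\,\alpha_i\bar\alpha_i'
 -2\Re\int\!\oint\kappa_\zeta\,\alpha_i\bar\nu_i'
 +\oint\!\oint\kappa\,\nu_i\bar\nu_i' .
\end{equation}
Since $|\alpha_i|^2\le|v_i|^2m$, we have
\[
 \tfrac12\bigl(|v_i|^2m'+|v_i'|^2m\bigr)-\Re(\alpha_i\bar\alpha_i')
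 \ge\tfrac12|\xi_i-\xi_i'|^2\,m\,m' .
\]
In view of $\kappa_\zz\le-|\kappa_\zeta|^2$, the double integral in \eqref{first} and the
first terms in \eqref{second} add up to at most $-I_2/2$.

On $b\D_t$ we have $|\nu_i|\le C\sqrt m$, so the last term in \eqref{second} is at most $CM$.
For the middle term, put $\Pi(\zeta)=\oint\sqrt{m'}/|\zeta-\zeta'|$. The Cauchy--Schwarz
inequality gives $\Pi^2\le CM/\delta$ and $\int\Pi^2\le CM$. Hence this term is at most
\[
 C\int\sqrt{mS}\;\Pi\le C\sqrt A\,\Bigl(\int(S_0+C)\,\Pi^2\Bigr)^{1/2}
 \le C\sqrt{AM(1+I_1)} .
\]
Since $\e A\le1$ and $\e M\le1$, \eqref{levi} now gives
$\frac3{16}I_1+\e I_2\le C+C\sqrt{1+I_1}$. This proves \eqref{I}. In particular,
$\int S\,\delta^{-1/2}\le C$.

{\em Step 3: A direction in which the domain grows.} Fix $Nd+1$ disjoint closed annuli
centered at $0$ in $\{r_0<|\zeta|<r_*\}$. On one of them, say $\cR$, we have $|h|\ge1/C$ and
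$|B|\ge1/C$. Over $\{r_0<|\zeta|<t\}$ write $\zeta f_\zeta=\sum a_ie_i$ with holomorphic
functions $a_i(\zeta)$. On $\cR$ the matrix $e^*He$ has trace $\le CS$ and determinant
$\ge1/C$, so $|a_i|^2\le CS^{N-1}m$. By H\"older's inequality,
\[
 \int_\cR|a_i|^{2/N}\le C\Bigl(\int S\Bigr)^{(N-1)/N}A^{1/N}\le CA^{1/N}.
\]
As $|a_i|^{2/N}$ is subharmonic, $|a_i|\le C\sqrt A$ on a smaller annulus.

Let $a_i/h=b_i^++b_i^-$ be the Laurent decomposition on $\cR$, with $b_i^-(\infty)=0$. Choose a
smooth radial function $\chi$, depending only on $\cR$, which increases from $0$ to $1$ across
a still smaller annulus. Set
\[
 c_i=\chi b_i^--(1-\chi)b_i^+,\qquad w=\sum_ic_iv_i,\qquad v=\chi\zeta f_\zeta-w .
\]
The Cauchy estimates give $\|c_i\|_{\cC^1(\bar\D)}\le C\sqrt A$. The section $v$ equals
$\sum b_i^+v_i$ on a disc containing $\{\chi\ne1\}$, and it equals
$\zeta f_\zeta-\sum b_i^-v_i$ where $\chi=1$. Thus $v$ is holomorphic and divisible by $h_0$,
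and it is of class $H^2$ in the chart.

Differentiating \eqref{chart} with $\dot t=t$ and $\dot j=0$ gives
\[
 \dot g(\zeta)=h_0(\zeta)\Bigl(\dot u(\zeta/t)-\frac\zeta t\,\frac{du}{d\zeta}(\zeta/t)\Bigr).
\]
Hence there is a holomorphic $\dot u$ for which $\dot f=-v$. It belongs to $L^{1,3}$, because
$\chi\zeta f_\zeta-v=w$ does. We claim that this tangent vector satisfies the lemma.

{\em Step 4: The first variation.} For a section $y$ of $f^*TY$ put
\[
 \ell(y)=2\Re\Bigl(-\int\Psi_\zeta\,\alpha_y+\oint\Psi\,\nu_y\Bigr).
\]
By \eqref{stokes}, this is the derivative of $E$ in the direction $y$ when $y$ is admissible,
so it then vanishes by (a). Since $|\Psi_\zeta|\delta^{1/4}$ is bounded, $\ell$ is continuous in
the $H^2$ norm. Approximating $v/h_0$ by its dilates, we conclude that $\ell(v)=0$.

To compute $\dot E$, pull back to $X_t$ by the flow of $\dot\zeta=\chi\zeta$. The pulled back
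maps have velocity $\dot f+\chi\zeta f_\zeta=w$, and therefore
\begin{equation}\label{dotE}
 \dot E=\int\bigl(t\,\di_t\phi+2\Re(\chi\zeta\Psi_\zeta)\bigr)\,m+\ell(w).
\end{equation}
We estimate this from both sides. On one hand,
\[
 \ell(w)=\ell(\chi\zeta f_\zeta)=-2\Re\int\chi\zeta\Psi_\zeta\,m+t\oint\Psi\,m .
\]
Since $\di_t\phi\ge0$ and $\Psi\ge1$, this gives $\dot E\ge t\oint m$.

On the other hand, $t\,\di_t\phi=-2\Re(\zeta\phi_\zeta)$ and $\kappa_\zeta$ is odd. Hence the
integral in \eqref{dotE} equals
\[
 \int(1-\chi)\,t\,\di_t\phi\;m
 +2\e\Re\iint\kappa_\zeta\,(\chi\zeta-\chi'\zeta')\,m\,m'\le CA+C\e A^2\le CA .
\]
There are three contributions to $\ell(w)$. Using $\alpha_w=\sum c_i\alpha_i$, we get
\[
 \Bigl|\int\phi_\zeta\,\alpha_w\Bigr|\le C\sqrt A\int\delta^{-1/4}\sqrt{mS}\le CA,
 \qquad
 \Bigl|\oint\Psi\,\nu_w\Bigr|\le C\Bigl(A\oint m\Bigr)^{1/2}.
\]
For the remaining contribution we symmetrize, and use
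$|c_i\xi_i-c_i'\xi_i'|\le C\sqrt A\,(|\xi_i-\xi_i'|+|\zeta-\zeta'||\xi_i'|)$ together with
$\int|\alpha_i|\le C\sqrt A$. This gives
\begin{align*}
 \e\Bigl|\int\psi_\zeta\,\alpha_w\Bigr|
 &\le\frac\e2\sum_i\iint|\kappa_\zeta|\,|c_i\xi_i-c_i'\xi_i'|\,m\,m'\\
 &\le C\e\sqrt A\,\bigl(A\sqrt{I_2}+A^{3/2}\bigr)\le CA ,
\end{align*}
where the last inequality follows from $\e I_2\le C$ and $\e A\le1$. Altogether,
\[
 r_*\oint m\le\dot E\le CA+C\Bigl(A\oint m\Bigr)^{1/2}.
\]
Hence $\oint m\le CA$, and then $\dot E\le CA\le CE$.
\end{proof}

\section{Proof of Theorem \ref{expansion}}
Let $\gamma\colon P\to\cM$ be the given map, and let $d=\dim P$. With $C_0$ from Lemma
\ref{critical}, set
\[
 \lambda=C_0+1,\qquad \Phi=\log E-\lambda\log t .
\]
Note that $\Phi>0$ on $\cM$. We choose the remaining constants in the following order.

The densities $m$ of the maps in the compact family $\gamma(P)$ are bounded in $L^p$ for some
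$p>1$. By \eqref{kernel} there is a number $\Phi_0$, independent of $\e$ and $\vartheta$, with
$\Phi\circ\gamma\le\Phi_0$. Choose $\eta>0$ with $r_1-\eta>r_*$ and $r_2+\eta<r_3$, and put
\[
 \Phi_1=\Phi_0+\lambda\eta/r_*+1,\qquad E_*=e^{\Phi_1}.
\]
Thus $\Phi\le\Phi_1$ implies $E\le E_*$. Choose $M$ with $\eta M/E_*>\Phi_1$, and then $\e$ with
$\e(E_*+M)\le1$. Finally, choose $\vartheta$ and the compact set $\cK$ as in Lemma
\ref{compact}, with $T=[r_1-\eta,r_2+\eta]$.

By Lemma \ref{critical}, in a chart around any point of $\cK$ at least one of the following
holds at that point:
\begin{itemize}
\item[(A)] there is a vector $y$ with $\dot j=0$ and $\dot t\ge0$ along which $\dot\Phi<0$;
\item[(B)] the Hessian of $\Phi$ is negative definite on a real $(d+1)$-dimensional subspace
$V$ of $u$-directions.
\end{itemize}
Indeed, if hypothesis (a) of the lemma fails we have (A), and if (a) holds but (b) fails we have
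(B). If both hold, the lemma gives a vector with $\dot\Phi\le C_0-\lambda<0$.

\begin{lemma}\label{descent}
There are a number $\beta>0$ and a neighborhood $\cN$ of $\cK$ with the following property. For
every $\beta_0>0$, every continuous map $\gamma_0\colon P\to\cM\cap\{t>r_*\}$ is homotopic to a
map $\gamma_1$ such that $\Phi\circ\gamma_1\le\Phi\circ\gamma_0+\beta_0$ on $P$, and
$\Phi\circ\gamma_1\le\Phi\circ\gamma_0-\beta$ on $\gamma_0^{-1}(\cN)$. The homotopy preserves the
jets on $\Lambda$, does not decrease $t$, and is stationary where $t\ge r_3$.
\end{lemma}

\begin{proof}
Cover $\cK$ by open sets $W_1,\ldots,W_k$, each contained in a chart, and choose continuous
functions $\theta_i\colon\cM\to[0,1]$ which equal $1$ on $W_i$. We arrange that on a ball of the
$i$-th chart, at positive distance from whose boundary $\theta_i$ is supported, we have $t<r_3$
and (A) or (B) holds uniformly, with a fixed vector $y_i$ or a fixed Euclidean subspace $V_i$.

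Let $s>0$ be small. The $i$-th move replaces a map $x\colon P\to\cM$ by
$x+s\,\theta_i(x)\,y$ in the $i$-th chart, where $y=y(p)$ is chosen as follows. In case (A) take
$y=y_i$. In case (B), the gradient of $\Phi$ along $V_i$ at $x(p)$ is a continuous function on
the closed set $x^{-1}(\operatorname{supp}\theta_i)$. Extend it to a map $P\to V_i$. Since
$\dim P<\dim V_i$, it can be approximated by a nowhere vanishing map $z$, and we take $y=-z/|z|$.
Given $\beta_1>0$, Taylor's formula shows in both cases that
\[
 \Phi\bigl(x+s\,\theta_i(x)\,y\bigr)\le\Phi(x)+\beta_1-c\,s^2\theta_i(x)^2
\]
if the approximation is close enough. Here $c>0$ does not depend on $x$, $s$ or $\beta_1$.

Perform the $k$ moves in succession. The moves depend continuously on the point and on the
displacement vector, which lies in a finite dimensional space. By compactness of $\cK$ we can
therefore fix $s$ and $\cN$ such that every point of $\cN$ stays in one and the same set $W_i$
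during all the moves. The lemma follows with $\beta=cs^2/2$, on taking
$k\beta_1\le\min\{\beta_0,\beta\}$.
\end{proof}

Choose an integer $k$ so large that $\tau=\eta/k$ has the following two properties:
$M\tau/E_*\le\beta$, and the restriction of any $(t,f)\in\cK$ to $X_{t-s}$, $0\le s\le\tau$,
belongs to $\cN$. Let $\theta$ be a continuous function with values in $[0,1]$ which equals $1$
for $t\le r_2+\eta$ and $0$ for $t\ge r_3$.

We deform $\gamma$ in $k$ rounds. In each round we first restrict every map from $X_t$ to
$X_{t-\tau\theta(t)}$, and then apply Lemma \ref{descent} with $\beta_0=1/k$. The resulting
homotopy preserves the jets, and it is stationary where $t\ge r_3$. In each round $t$ decreases by
at most $\tau$, and $\Phi$ increases by at most $\lambda\tau/r_*+1/k$. Hence $t\ge r_1-\eta$,
$\Phi\le\Phi_1$ and $E\le E_*$ at all stages.

Fix $p\in P$, and suppose that its image $(t,f)$ at the beginning of some round has
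$t\le r_2+\eta$. There are two possibilities.
\begin{itemize}
\item The integral of $m$ over $b\D_r$ exceeds $M$ for every $r\in(t-\tau,t)$. Then the
restriction decreases $E$ by at least $M\tau$, and $\log E$ by at least $M\tau/E_*$.
\item This integral is at most $M$ for some $r\in(t-\tau,t)$. Then $(r,f|_{X_r})\in\cK$, so the
restriction of $f$ to $X_{t-\tau}$ lies in $\cN$. The second half of the round decreases $\Phi$
by at least $\beta\ge M\tau/E_*$.
\end{itemize}
In both cases the round changes $\Phi$ by at most $\lambda\tau/r_*+1/k-M\tau/E_*$. If
$t\le r_2+\eta$ held at the beginning of every round, the final value of $\Phi$ at $p$ would be at
most $\Phi_1-\eta M/E_*<0$, which is impossible. Hence $t>r_2+\eta$ at the beginning of some
round. Afterwards $t$ decreases by at most $\eta$, so its final value exceeds $r_2$. \qed

\section{Examples and problems}
The first example makes Theorem \ref{main} (i) explicit.

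\begin{example}
The surface $\bar D$ is homotopy equivalent to a bouquet of $b=b_1(D)$ circles. For $Y$ as in
Theorem \ref{main} and $i\ge2$, the homotopy groups based at a constant map are therefore
\[
 \pi_i(L(D,Y))\cong\pi_i(Y)\oplus\pi_{i+1}(Y)^{b}.
\]
If $Y$ is simply connected, then $L(D,Y)$ is connected and has fundamental group
$H_2(Y,\Z)^b$. For a smooth quintic threefold this group is $\Z^b$.
\end{example}

The second example shows that the content of the theorem lies in the parameters, and that some
hypothesis on $Y$ is needed.

\begin{example}
Let $Y\subset\mathbb P^3$ be a smooth Kobayashi hyperbolic surface \cite{BG}, and let
$D=\{1/r<|z|<r\}$. Since $Y$ is simply connected, every continuous map $\bar D\to Y$ is homotopic
to a holomorphic one, namely to a constant. However, for large $r$ every holomorphic map $D\to Y$
sends the unit circle into a small geodesic ball. The restriction map $L(D,Y)\to\cC(S^1,Y)$ is
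then homotopic to a map into the constant loops, so it is trivial on fundamental groups. As
$\pi_1(\cC(S^1,Y))=\pi_2(Y)\ne0$, Theorem \ref{main} (i) fails.
\end{example}

Our method preserves finite jets, but it gives no approximation on open sets. For this reason it
does not reach surfaces with punctures, and it does not show that $Y$ is an Oka manifold.

\begin{problem}
Can the homotopy in Theorem \ref{expansion} be chosen arbitrarily close to stationary on
$\bar X_{r_0}$? Does Theorem \ref{main} (i) hold for the space of holomorphic maps from an
arbitrary open Riemann surface, such as $\C^*$?
\end{problem}

\begin{problem}
Does Theorem \ref{main} hold for strongly pseudoconvex Stein domains $D$ of dimension at least
two? The frames in Lemma \ref{critical} come from a factorization theorem in one variable, so a
new idea seems to be needed.
\end{problem}

\end{document}
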